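# Screening Analysis for the Cholesky Factorization on Planar and Minor-Free Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Cholesky factor of the inverse of an $n\times n$ Stieltjes matrix whose graph is planar or, more generally, excludes a fixed minor. The entries and the vertex degrees are otherwise arbitrary. We prove that the unknowns can be ordered so that each row of the factor has $O(\log^{14}(n/\varepsilon))$ entries of relative size at least $\varepsilon$. The analysis extends to effective resistances and to incomplete factorizations with a drop tolerance. It also shows that a minor-free resistor network with $k$ terminals is equivalent, up to relative error $\varepsilon$, to a network with $2k$ nodes and $O(k\log^{14}(k\kappa/\varepsilon))$ resistors, where $\kappa$ is the condition number of the response matrix. Earlier bounds that are nearly linear in $k$ carry a factor $\varepsilon^{-2}$. The row estimate fails for complete graphs and for the three-dimensional grid.

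## 1 Introduction

The Green's function of an elliptic operator is a dense matrix, yet its Cholesky factor often has very few significant entries. In spatial statistics this is called the screening effect: conditioning on a few values of a field removes most of its long range correlations [20, 21]. The same phenomenon is behind several fast solvers and compression methods, see for instance [14, 17, 18].

The available sparsity estimates are of two kinds.

1. *Analytic estimates* depend polylogarithmically on the accuracy. The closest to ours are those of Schäfer, Sullivan and Owhadi [18], see also [17]. They concern uniformly elliptic operators of order $2s$ in dimension $d$ and homogeneously distributed points, and their constants depend on the ellipticity bounds. Point values are admitted when $s>d/2$. For second order operators in the plane they are replaced by local averages.
2. *Combinatorial estimates* allow arbitrary weights, but are polynomial in the size or in $1/\varepsilon$. On planar graphs, nested dissection [12] gives rows of length $O(\sqrt n)$ in the factor of the inverse. Approximate elimination [10], short vectors representing effective resistances [19], and sparsifiers for $k$ terminals [2, 6, 11] all cost a factor $\varepsilon^{-2}$. For general graphs this factor is unavoidable even for sketching cuts [4]. Exact representations have size of order $k^2$, also when the terminals lie on one face of a planar network [5].

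This paper addresses the question of whether a planar graph, with no further hypothesis, gives both advantages: arbitrary weights and polylogarithmic dependence on the accuracy. The answer is affirmative, and it remains so for every excluded minor. We obtain:

- *A screening estimate with arbitrary weights.* In a suitable ordering, every row of the Cholesky factor of the Green's function has $O(\log^{14}(n/\varepsilon))$ entries of relative size at least $\varepsilon$ (Theorem 5.1). The unknowns are the nodal values, and the bound involves neither the contrast nor the condition number.
- *Two consequences for computation.*
  1. Effective resistances are determined to relative accuracy $\varepsilon$ by polylogarithmically many numbers per vertex (Corollary 5.2).
  2. Incomplete Cholesky factorization with a drop tolerance keeps polylogarithmically many entries per column (Theorem 5.3).
- *Vertex sparsifiers of high accuracy.* The size $O(k/\varepsilon^2)$ is replaced by $O(k\log^{14}(k\kappa/\varepsilon))$, for any position of the terminals (Theorem 5.4). For polynomially bounded $\kappa$, the size thus stays nearly linear when $\varepsilon$ is any inverse power of $k$. The earlier bounds are no better than $k^2$ once $\varepsilon\le k^{-1/2}$.

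The proof compares two estimates. If no single pivot removes a noticeable part of the remaining correlations, then the flow lines carrying those correlations rarely meet. In a minor-free graph, many well spread paths must meet often. The first estimate is the main new step, and it uses the exponential shifts of Miller, Peng and Xu [15]. The second is a variant of the crossing inequalities of Biswal, Lee and Rao [3], see also [7].

Section 2 fixes the setting, and Section 3 collects the preliminary lemmas. Section 4 contains the intersection estimate and the selection of the pivots. These are applied in Section 5. Section 6 gives two examples showing the role of the assumption on the graph.

## 2 The matrix and network problems

### 2.1 The matrix problem

Let $V$ be a set of $n\ge2$ indices, let $M$ be a symmetric positive definite matrix indexed by $V$, and set $\Theta=M^{-1}$. The graph $\Gamma$ of $M$ joins $a\ne b$ when $M_{ab}\neq0$. We use two assumptions.

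- **A1)** $M$ is a Stieltjes matrix: $c_{ab}:=-M_{ab}\ge0$ for all $a\ne b$.
- **A2)** $\Gamma$ has no $K_h$ minor, for a given integer $h\ge3$.

Planar graphs satisfy A2 with $h=5$. Both assumptions are invariant under positive diagonal scaling of $M$.

For $A\subset V$, let $G_A$ be the inverse of the principal submatrix of $M$ on $V\setminus A$, extended by zero. Thus $G_\emptyset=\Theta$ and, for $y\notin A$,
$$
G_{A\cup\{y\}}(a,b)=G_A(a,b)-\frac{G_A(a,y)\,G_A(y,b)}{G_A(y,y)} . \tag{2.1}
$$
Given an ordering of $V$, let $A(x)$ be the set of strict predecessors of $x$. By (2.1), the Cholesky factorization $\Theta=FF^T$ in that ordering is given by
$$
F_{vx}=\frac{G_{A(x)}(v,x)}{G_{A(x)}(x,x)^{1/2}} . \tag{2.2}
$$
Row $v$ of $F$ has Euclidean norm $\Theta_{vv}^{1/2}$. We write $M^S$ for the Schur complement of $M$ onto $S\subset V$.

### 2.2 The network problem

A *network* is a connected simple graph with positive conductances $c_{ab}$. Its *response matrix* on a set $T$ of $k$ terminals is defined by
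$$
g^T\Lambda g=\min\Big\{\sum_{\{a,b\}}c_{ab}\,(u(a)-u(b))^2\ :\ u|_T=g\Big\}.
$$
Equivalently, $\Lambda$ is the Schur complement of the Laplacian onto $T$. Its condition number is the ratio of its extreme nonzero eigenvalues. An *$\varepsilon$-sparsifier* is a network containing $T$ whose response matrix satisfies
$$
(1-\varepsilon)\Lambda\preceq\widetilde\Lambda\preceq(1+\varepsilon)\Lambda .
$$
Deleting one row and the corresponding column from a Laplacian is called *grounding* that vertex. The resulting matrix satisfies A1.

Throughout, $\lesssim$ hides an absolute constant, and we set
$$
C_h=h^4\log h,\qquad J=\lfloor\log_2 n\rfloor+1 .
$$

## 3 Preliminary results

We first record some elementary properties of Green's functions.

**Lemma 3.1.** *Let A1 hold and let $A\subset V$.*

1. *$G_A\ge0$, and $G_A(a,b)>0$ exactly when $a,b$ lie in the same component of $\Gamma-A$.*
2. *The entries of $G_A$ do not increase when $A$ grows, and*
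$$
G_A(a,y)\,G_A(y,b)\le G_A(a,b)\,G_A(y,y). \tag{3.1}
$$
3. *If $x\notin A$, then $G_A(v,x)/G_A(x,x)\le\Theta_{vx}/\Theta_{xx}$.*
4. *If $A\subset S$ and $s\ne x$ belong to $S\setminus A$, then $0\le -M^S_{sx}\le M_{ss}M_{xx}\,G_A(s,x)$.*

*Proof.* Item 1 is the classical positivity of the inverse of an irreducible Stieltjes matrix. Item 2 follows from item 1 and (2.1).

For item 3, add a vertex $y\ne x$ to $A$ and write $G=G_A$. By (2.1), the ratio does not increase provided that
$$
G(y,x)\,\big[G(v,y)G(x,x)-G(v,x)G(x,y)\big]\ge0 .
$$
This holds by (3.1).

For item 4, note that eliminating a variable preserves A1 and does not increase the diagonal. Let $B$ be the principal submatrix of $M^S$ on $S\setminus A$. Its inverse $Z$ is the restriction of $G_A$ to $S\setminus A$. From $(BZ)_{sx}=0$ and $Z\ge0$ we get
$$
B_{ss}Z_{sx}\ge|B_{sx}|\,Z_{xx}\ge|B_{sx}|/B_{xx},
$$
which is the claim. ∎

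The excluded minor enters only through the next lemma. By the theorem of Kostochka and Thomason [9, 22], there is an integer $d\ge1$ with $d^2\lesssim C_h$ such that every simple graph with $N$ vertices and more than $dN$ edges has a $K_{h(h-1)}$ minor. We fix such a $d$.

**Lemma 3.2.** *Let A2 hold and let $X\subset V$ have $N$ elements. Let $(e,Q)$ be random, where $e$ is a two-element subset of $X$ and $Q\supset e$ is a connected vertex set of $\Gamma$. Let $(e',Q')$ be an independent copy. If an integer $m\ge4dN$ satisfies $m\,\mathbb P(e=e')\le1$, then*
$$
\mathbb P(Q\cap Q'\neq\emptyset)\ge\frac{m}{32\,d^2N^2}.
$$

*Proof.* We start with a deterministic statement. Let $H$ be a simple graph on $X'\subset X$. Suppose each edge $e$ of $H$ has a connected set $Q_e\supset e$ in $\Gamma$, with $Q_e\cap Q_f=\emptyset$ whenever $e\cap f=\emptyset$. We claim that $H$ has at most $d|X'|$ edges.

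Otherwise $H$ has a $K_{h(h-1)}$ minor. Label its branch sets $B_{ij}$, with $i\ne j$ in $\{1,\dots,h\}$. The sets $B_i=\bigcup_jB_{ij}$ are disjoint, connected in $H$, and have at least two vertices each. For $i<j$, choose an edge $e_{ij}$ of $H$ between $B_{ij}$ and $B_{ji}$. These edges are pairwise disjoint.

Let $R_i$ be the union of the sets $Q_e$ over the edges $e\subset B_i$. The sets $R_i$ are connected in $\Gamma$ and pairwise disjoint. The set $Q_{e_{ij}}$ meets $R_i$ and $R_j$, but no other $R_l$ and no other $Q_{e_{i'j'}}$. Taking in each $Q_{e_{ij}}$ a shortest path from $R_i$ to $R_j$ gives a $K_h$ minor of $\Gamma$. This proves the claim.

We now use the sampling proof of the crossing number inequality [1]. Draw $m$ independent copies of $(e,Q)$. Retain each point of $X$ independently with probability $\sigma=4dN/m$, and keep the copies for which both points of $e$ are retained. Delete one copy from each pair with $e=e'$, and one from each pair with $e\cap e'=\emptyset$ and $Q\cap Q'\ne\emptyset$. The claim applies to the remaining copies. Taking expectations,
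$$
\sigma^2m-\tfrac12\sigma^2m^2\,\mathbb P(e=e')-\tfrac12\sigma^4m^2\,\mathbb P(Q\cap Q'\ne\emptyset)\le d\sigma N=\tfrac14\sigma^2m .
$$
Hence $\mathbb P(Q\cap Q'\ne\emptyset)\ge1/(2\sigma^2m)$, as required. ∎

In the rest of this section we assume A1, fix $A$, and write $G=G_A$. For $a,b\notin A$, the squared correlation is
$$
\rho(a,b)=\frac{G(a,b)^2}{G(a,a)\,G(b,b)}\in[0,1].
$$
A *pair* is an ordered couple $\omega=(v,x)$ with $v\ne x$ and $G(v,x)>0$. Let $D_\omega$ be the component of $\Gamma-A$ containing $v$ and $x$. For $y\notin A$ set
$$
\pi_\omega(y)=\frac{G(v,y)\,G(y,x)}{G(v,x)\,G(y,y)}\in[0,1]. \tag{3.2}
$$
This function is positive exactly on $D_\omega$, and equals $1$ at $v$ and $x$. By (2.1), adding $y$ to $A$ multiplies $G(v,x)$ by $1-\pi_\omega(y)$.

We attach a network to each pair, by a Doob transform. For adjacent $a,b\in D_\omega$ and $e=\{a,b\}$, set
$$
\alpha_{ab}=c_{ab}\,\frac{G(v,a)\,G(b,x)}{G(v,x)},\qquad w_e=\alpha_{ab}+\alpha_{ba},\qquad f_e=|\alpha_{ab}-\alpha_{ba}| .
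$$
Add a vertex $*$, joined to $v$ and to $x$ by two edges with $w_e=f_e=1$. Functions $z$ on $D_\omega$ are extended by $z(*)=0$. With $|\nabla_ez|=|z(a)-z(b)|$, their energy is
$$
\mathcal E_\omega(z)=\sum_ew_e\,|\nabla_ez|^2 .
$$
Sums over $e$ always include the two added edges.

**Lemma 3.3.** *Let A1 hold. For each pair $\omega=(v,x)$,*
$$
\sum_e\frac{f_e^2}{w_e}\le2+\frac12\log\frac1{\rho(v,x)} . \tag{3.3}
$$
*Moreover, there is a random path $\gamma_\omega$ from $v$ to $x$ in $D_\omega$ such that, for all $z\ge0$,*
$$
\mathbb E\,\max_{\gamma_\omega}z\le\sum_ef_e\,|\nabla_ez| . \tag{3.4}
$$

*Proof.* The equations satisfied by $G(v,\cdot)$ and $G(\cdot,x)$ give
$$
\sum_{b\in D_\omega}(\alpha_{ab}-\alpha_{ba})=\delta_v(a)-\delta_x(a),
$$
where $\alpha_{ab}=0$ for non-adjacent vertices. So $\alpha_{ab}-\alpha_{ba}$ is a unit flow from $v$ to $x$.

Set $r=G(\cdot,x)/G(v,\cdot)$. Since $\alpha_{ab}/\alpha_{ba}=r(b)/r(a)$, the function $r$ increases along the flow, which is therefore acyclic. An acyclic unit flow is a convex combination of directed paths from $v$ to $x$. We let $\gamma_\omega$ have this law, so that it uses each edge $e$ of $D_\omega$ with probability $f_e$. Then (3.4) follows from
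$$
\max_{\gamma_\omega}z\le z(v)+\sum_{e\in\gamma_\omega}|\nabla_ez| .
$$

On the edges of $D_\omega$ we have $f_e/w_e=\tanh(\tfrac12|\nabla_e\log r|)\le\tfrac12|\nabla_e\log r|$. Their contribution to (3.3) is thus at most
$$
\tfrac12\,\mathbb E\sum_{e\in\gamma_\omega}|\nabla_e\log r|=\tfrac12\log\frac{r(x)}{r(v)}=\tfrac12\log\frac1{\rho(v,x)} .
$$
The added edges contribute $2$. ∎

The next lemma provides a cutoff function around each vertex, with energy controlled by $\pi_\omega$.

**Lemma 3.4.** *Let A1 hold, let $\omega$ be a pair and let $y\in D_\omega$. The function*
$$
\varphi_y(a)=\rho(a,y)\,\frac{\pi_\omega(y)}{\pi_\omega(a)},\qquad a\in D_\omega,
$$
*satisfies $0\le\varphi_y\le1$ and $\mathcal E_\omega(\varphi_y)\le8\,\pi_\omega(y)$.*

*Proof.* Write $U=G(v,\cdot)$ and $W=G(\cdot,x)$. Then $\varphi_y=\chi^+\chi^-$, where
$$
\chi^+(a)=\frac{G(a,y)\,W(y)}{G(y,y)\,W(a)},\qquad \chi^-(a)=\frac{G(a,y)\,U(y)}{G(y,y)\,U(a)} .
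$$
Both factors lie in $[0,1]$ by (3.1).

In this proof, let $M$ denote the principal submatrix on $D_\omega$, so that $MU=\delta_v$ and $MW=\delta_x$. For any function $z$, expanding the square gives
$$
\sum_{b\in D_\omega\setminus\{a\}}c_{ab}W(b)\,(z(b)-z(a))^2=\big[-M(Wz^2)+2z\,M(Wz)-z^2MW\big](a).
$$
Multiply by $U(a)/G(v,x)$ and sum over $a$. The first and third terms on the right become $-z(v)^2$ and $-z(x)^2$. Therefore
$$
\mathcal E_\omega(z)=\frac2{G(v,x)}\sum_aU(a)\,z(a)\,[M(Wz)](a).
$$
For $z=\chi^+$ we have $M(Wz)=\delta_y\,W(y)/G(y,y)$ and $z(y)=1$. Hence $\mathcal E_\omega(\chi^+)=2\pi_\omega(y)$. Exchanging $v$ and $x$ gives the same value for $\chi^-$. We conclude from $|\nabla_e\varphi_y|\le|\nabla_e\chi^+|+|\nabla_e\chi^-|$. ∎

## 4 A general intersection analysis

The following estimate holds on every graph. We keep $A$ fixed and use the notation of Section 3.

**Theorem 4.1.** *Let A1 hold and let $L\ge\max\{1,\log n\}$. Let $\omega=(v,x)$ be a random pair such that $\rho(v,x)\ge e^{-2L}$ always, and set*
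$$
p=\max_{y\notin A}\mathbb E\,\pi_\omega(y).
$$
*Let $\gamma$ be obtained by drawing $\omega$ and then $\gamma_\omega$, and let $\gamma'$ be an independent copy. Then*
$$
\mathbb P(\gamma\text{ and }\gamma'\text{ have a common vertex})\lesssim L^9p . \tag{4.1}
$$

*Proof.* Since $\pi_\omega(v)=1$, we have $p\ge1/n$. For $Y\subset V\setminus A$ and $0\le j\le J$, define
$$
B_j(Y)=\{a\notin A:\ \rho(a,y)\ge e^{-j/J}\text{ for some }y\in Y\},
$$
$$
q_j=\max_{|Y|\le n/2^j}\mathbb P\big(\gamma\cap\gamma'\cap B_j(Y)\ne\emptyset\big).
$$
The left-hand side of (4.1) is $q_0$, while $q_J=0$. We will show that
$$
\Big(1-\frac1{2J}\Big)q_j\le q_{j+1}+CL^8p,\qquad 0\le j<J, \tag{4.2}
$$
with an absolute constant $C$. Since $(1-\frac1{2J})^J\ge\frac12$ and $J\lesssim L$, this implies (4.1). Fix $j<J$ with $q_j>0$, and a set $Y$ attaining $q_j$.

*Step 1: cells that do not depend on $\omega$.* Set
$$
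\beta=J\log(4nJ),\qquad\theta=\frac1{4J\beta},
$$
so that $1\le\theta^{-1}\lesssim L^3$. As in [15], draw independent exponential variables $s_y$, $y\in Y$, of rate $\beta$. Define the disjoint cells
$$
K_y=\big\{a\in B_j(Y):\ e^{s_y}\rho(a,y)\ge e^{\theta}e^{s_{y'}}\rho(a,y')\ \text{ for all }y'\in Y\setminus\{y\}\big\}.
$$

Fix $a\in B_j(Y)$ and condition on all shifts but $s_y$. The event that $y$ maximizes $e^{s_y}\rho(a,y)$ has the form $\{s_y\ge t\}$, and then $\{a\in K_y\}=\{s_y\ge t+\theta\}$. We always have $\mathbb P(s_y\ge t+\theta)\ge e^{-\beta\theta}\,\mathbb P(s_y\ge t)$. Summing over $y$, the point $a$ lies in some cell with probability at least $e^{-\beta\theta}\ge1-\frac1{4J}$. Also,
$$
\mathbb P\big(\max_ys_y>1/J\big)\le ne^{-\beta/J}=\frac1{4J}.
$$

Apply these bounds to one chosen point of $\gamma\cap\gamma'\cap B_j(Y)$, whenever this set is not empty. By averaging, we can fix shifts $s_y\in[0,1/J]$ such that
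$$
\mathbb P\Big(\gamma\cap\gamma'\cap\bigcup_yK_y\ne\emptyset\Big)\ge\Big(1-\frac1{2J}\Big)q_j . \tag{4.3}
$$
For $a\in K_y$ we have $e^{s_y}\rho(a,y)\ge e^{-j/J}$, and hence
$$
\rho(a,y)\ge e^{-(j+1)/J}\ge e^{-1}. \tag{4.4}
$$

*Step 2: cutoff functions that depend on $\omega$.* Fix $\omega$ and write $\pi=\pi_\omega$. Split $Y\cap D_\omega$ into the classes
$$
Y_i=\{y\in Y:\ 2^{-i-1}<\pi(y)\le2^{-i}\},\qquad i\ge0 .
$$
For $y\in Y_i$, define on $D_\omega$
$$
u_y(a)=e^{s_y}\,2^{-i}\,\frac{\rho(a,y)}{\pi(a)},\qquad z_y=\Big(u_y-\max_{y'\in Y_i\setminus\{y\}}u_{y'}\Big)_+ ,
$$
where an empty maximum is zero. The function $u_y$ is a constant multiple of $\varphi_y$, with a factor smaller than $6$. So Lemma 3.4 gives $\mathcal E_\omega(u_y)\lesssim\pi(y)$.

Let $a\in K_y\cap D_\omega$. The bound $\varphi_a(y)\le1$ reads $\pi(a)\le\pi(y)/\rho(a,y)$. Together with (4.4), it gives $u_y(a)\ge\rho(a,y)^2\ge e^{-2}$. By the definition of $K_y$, we also have $u_{y'}(a)\le e^{-\theta}u_y(a)$ for the other $y'\in Y_i$. Thus
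$$
z_y\gtrsim\theta\quad\text{on }K_y\cap D_\omega . \tag{4.5}
$$

Within one class, at most one $z_y$ is nonzero at each vertex. On each edge $e$, therefore, at most two of them have $\nabla_ez_y\ne0$. Moreover $|\nabla_ez_y|\le2\max_{y'\in Y_i}|\nabla_eu_{y'}|$. Set
$$
I_y=\sum_{e:\ \nabla_ez_y\ne0}\frac{f_e^2}{w_e}.
$$
These observations and (3.3) give, for every $i$,
$$
\sum_{y\in Y_i}\mathcal E_\omega(z_y)\le8\sum_{y\in Y_i}\mathcal E_\omega(u_y)\lesssim\sum_{y\in Y_i}\pi(y),\qquad\sum_{y\in Y_i}I_y\lesssim L . \tag{4.6}
$$

We now combine the classes. For $y\in Y_i$, set
$$
(\xi_y,\zeta_y)=\begin{cases}(\mathcal E_\omega(z_y),\ I_y)&\text{if }i\le3J,\\ (n\,\mathcal E_\omega(z_y),\ I_y/n)&\text{if }i>3J.\end{cases}
$$
For $y\in Y\setminus D_\omega$, set $\xi_y=\zeta_y=0$. There are at most $n$ nonempty classes, and $\pi(y)\le n^{-3}$ in those with $i>3J$. Hence (4.6) yields
$$
\sum_{y\in Y}\xi_y\lesssim\sum_{y\in Y}\pi(y)+\frac1n,\qquad\sum_{y\in Y}\zeta_y\lesssim L^2 . \tag{4.7}
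$$
By (4.5), (3.4) and the Cauchy–Schwarz inequality,
$$
\mathbb P(\gamma_\omega\cap K_y\ne\emptyset)\lesssim\theta^{-1}(\xi_y\zeta_y)^{1/2}. \tag{4.8}
$$
This also holds for $y\notin D_\omega$, since then $K_y\cap D_\omega=\emptyset$ by (4.4).

*Step 3: averaging over $\omega$.* Let $t_y=\mathbb P(\gamma\cap K_y\ne\emptyset)$. From (4.7), (4.8), the Cauchy–Schwarz inequality and $p\ge1/n$, we obtain
$$
t_y^2\lesssim\theta^{-2}\,\mathbb E\xi_y\;\mathbb E\zeta_y,\qquad\sum_y\mathbb E\xi_y\lesssim p\,|Y|,\qquad\sum_y\mathbb E\zeta_y\lesssim L^2 .
$$
Let $Y'$ consist of the $\lfloor|Y|/2\rfloor$ elements of $Y$ with the largest $\mathbb E\xi_y$. Every other element has $\mathbb E\xi_y\lesssim p$. By independence, the probability that $\gamma$ and $\gamma'$ meet in a cell $K_y$ with $y\notin Y'$ is at most
$$
\sum_{y\in Y\setminus Y'}t_y^2\lesssim\theta^{-2}L^2p\lesssim L^8p .
$$
By (4.4), the remaining cells lie in $B_{j+1}(Y')$, and $|Y'|\le n/2^{j+1}$. The paths meet in those cells with probability at most $q_{j+1}$. Combining this with (4.3) proves (4.2). ∎

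### 4.1 Reduction to a single pivot

Under A2, Theorem 4.1 and Lemma 3.2 force the existence of an effective pivot.

**Proposition 4.2.** *There is an absolute constant $C_0$ with the following property. Let A1 and A2 hold, let $L\ge\max\{1,\log n\}$ and $R\ge1$, and let $A,X\subset V$. Let $\mathcal P$ be a nonempty set of pairs $(v,x)$ for $G_A$, with $x\in X$ and $\rho(v,x)\ge e^{-2L}$. Suppose that each first coordinate occurring in $\mathcal P$ occurs at least $\Delta$ times, where*
$$
\Delta\ge C_0\,d^2L^9R^2 .
$$
*Then some $y\notin A$ satisfies*
$$
\frac1{|\mathcal P|}\sum_{\omega\in\mathcal P}\pi_\omega(y)\ge\frac R{|X|}.
$$

*Proof.* Let $N=|X|$, let $\omega=(v,x)$ be uniform on $\mathcal P$, and define $p$ as in Theorem 4.1. Suppose that $p<R/N$.

Choose $x'$ uniformly among the vertices other than $x$ such that $(v,x')\in\mathcal P$. Then $(v,x')$ is also uniform on $\mathcal P$. Set
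$$
e=\{x,x'\},\qquad Q=\gamma_{(v,x)}\cup\gamma_{(v,x')} .
$$
The set $Q$ is connected and contains $e$.

Since $\pi_\omega(x)=1$, the vertex $x$ takes any given value with probability at most $p$. So $e$ takes any given value with probability at most $2p/(\Delta-1)\le4R/(\Delta N)$. If $C_0\ge32$, we may apply Lemma 3.2 with
$$
m=\Big\lfloor\frac{\Delta N}{4R}\Big\rfloor\ge\frac{\Delta N}{8R}\ge4dN .
$$
On the other hand, Theorem 4.1 applies to each of the four couples of paths formed from $Q$ and an independent copy $Q'$. Therefore
$$
\frac{\Delta}{256\,d^2RN}\le\mathbb P(Q\cap Q'\ne\emptyset)\lesssim L^9\,\frac RN .
$$
This is a contradiction when $C_0$ is large enough. ∎

Repeating this choice screens any set by means of half as many pivots.

**Proposition 4.3.** *Let A1 and A2 hold and let $0<\eta\le1/2$. There is $\Delta\lesssim C_h\log^{13}(n/\eta)$ with the following property. For every $X\subset V$ there is $A\subset V$, with $|A|\le|X|/2$, such that*
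$$
\#\big\{x\in X\setminus\{v\}:\ G_A(v,x)\ge\eta\,(\Theta_{vv}\Theta_{xx})^{1/2}\big\}<\Delta\qquad\forall v\in V. \tag{4.9}
$$

*Proof.* By diagonal scaling we may assume that $\Theta_{vv}=1$ for all $v$. Then $0\le G_A\le1$ for every $A$. Set
$$
L=\log(n/\eta),\qquad R=18L^2,\qquad\Delta=\lceil C_0d^2L^9R^2\rceil,\qquad N=|X| .
$$
If $N<\Delta$, take $A=\emptyset$. Assume from now on that $N\ge\Delta$.

For any $A$, let $\mathcal P(A)$ be the set of pairs $(v,x)$ such that $v$ violates (4.9) and $x$ is one of the vertices counted there. This set decreases as $A$ grows. Its elements satisfy $\rho(v,x)\ge\eta^2\ge e^{-2L}$. Consider the potential
$$
\Phi(A)=\sum_{(v,x)\in\mathcal P(A)}\Big(1+\log\frac{G_A(v,x)}\eta\Big),
$$
whose terms all lie in $[1,2L]$.

Start from $A=\emptyset$. While $\mathcal P(A)\ne\emptyset$, add to $A$ a vertex $y$ maximizing $\sum_{\omega\in\mathcal P(A)}\pi_\omega(y)$. If $\omega$ remains in $\mathcal P$, its term decreases by $-\log(1-\pi_\omega(y))\ge\pi_\omega(y)$. If it leaves, its term decreases by at least $1\ge\pi_\omega(y)$. Proposition 4.2 therefore gives
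$$
\Phi(A\cup\{y\})\le\Phi(A)-\frac RN\,|\mathcal P(A)|\le\Big(1-\frac{9L}N\Big)\Phi(A).
$$
Initially $\Phi\le2Ln^2<e^{3L}$. Within $\lfloor N/2\rfloor\ge N/3$ steps we thus reach $\Phi<1$, which means that $\mathcal P(A)=\emptyset$. ∎

**Remark 1.** The paths and the random shifts occur only in the analysis. The construction is a deterministic pivoting rule based on (2.1) and (3.2), and it needs polynomially many arithmetic operations. We do not claim that the pivots can be found in nearly linear time, and we have not optimized the powers of the logarithm.

## 5 Analysis of some sparse approximations

All the results below use the same hierarchy. Given $X_0\subset V$ and $\eta$, let $X_{j+1}$ be the set $A$ that Proposition 4.3 provides for $X=X_j$. Then
$$
X_J=\emptyset,\qquad\sum_j|X_j|\le2|X_0| .
$$
The sets $X_j$ need not be nested. The *level* of $x\in\bigcup_jX_j$ is $\ell(x)=\max\{j:x\in X_j\}$. Summing (4.9) over the levels, we get for every $v\in V$
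$$
\#\Big\{x\in\bigcup_jX_j\setminus\{v\}:\ G_{X_{\ell(x)+1}}(v,x)\ge\eta\,(\Theta_{vv}\Theta_{xx})^{1/2}\Big\}\lesssim C_h\log^{14}(n/\eta). \tag{5.1}
$$
When $X_0=V$, we order $V$ by decreasing level, breaking ties arbitrarily, and call this the *$\eta$-ordering*. It satisfies
$$
X_{\ell(x)+1}\subset A(x)\qquad\forall x\in V. \tag{5.2}
$$

### 5.1 Truncation of the exact factor

**Theorem 5.1.** *Let A1 and A2 hold and let $0<\varepsilon\le1/2$. In the $\varepsilon^2$-ordering, the Cholesky factor $F$ of $\Theta=M^{-1}$ satisfies*
$$
\#\big\{x\in V:\ |F_{vx}|\ge\varepsilon\,\Theta_{vv}^{1/2}\big\}\lesssim C_h\log^{14}(n/\varepsilon)\qquad\forall v\in V .
$$

*Proof.* By (2.2), (5.2) and items 2 and 3 of Lemma 3.1,
$$
F_{vx}^2=G_{A(x)}(v,x)\,\frac{G_{A(x)}(v,x)}{G_{A(x)}(x,x)}\le G_{X_{\ell(x)+1}}(v,x)\,\frac{\Theta_{vx}}{\Theta_{xx}}\le G_{X_{\ell(x)+1}}(v,x)\Big(\frac{\Theta_{vv}}{\Theta_{xx}}\Big)^{1/2}.
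$$
So $F_{vx}^2<\varepsilon^2\Theta_{vv}$, unless $x=v$ or $x$ is counted in (5.1) with $\eta=\varepsilon^2$. ∎

**Corollary 5.2.** *Let $0<\varepsilon\le1/2$.*

1. *Under A1 and A2, there is a matrix $\widetilde F$, triangular after reordering, with $\lesssim C_h\log^{14}(n/\varepsilon)$ nonzero entries per row, such that*
$$
|\Theta_{uv}-(\widetilde F\widetilde F^T)_{uv}|\le\varepsilon\,(\Theta_{uu}\Theta_{vv})^{1/2}\qquad\forall u,v\in V .
$$
2. *Consider a $K_h$-minor-free network with $n\ge3$ vertices and conductances in $[1,U]$. Each vertex $v$ can be given a vector $\widetilde F_v$ with $\lesssim C_h\log^{14}(nU/\varepsilon)$ nonzero entries, such that $|\widetilde F_u-\widetilde F_v|^2$ is within a factor $1\pm\varepsilon$ of the effective resistance between $u$ and $v$.*

*Proof.* Apply Theorem 5.1 with a threshold $\delta$, and set the entries below the threshold to zero. Row $v$ changes by at most $\delta(n\Theta_{vv})^{1/2}$ in norm, and its norm does not increase. The choice $\delta=\varepsilon/(2\sqrt n)$ gives item 1.

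For item 2, ground one vertex and assign to it the zero vector. The effective resistance between distinct vertices $u,v$ is $|F_u-F_v|^2$, and it lies in $[1/(nU),\,n]$. In particular $\Theta_{vv}\le n$, so truncation changes $|F_u-F_v|$ by at most $2\delta n$. It suffices to take $\delta=\varepsilon/(6n^{3/2}U^{1/2})$. ∎

### 5.2 Incomplete factorization with a drop tolerance

We now factor $M$ itself. The variables are eliminated one at a time. Just before a variable is eliminated, the off-diagonal entries of modulus less than $\tau$ in its row and column are set to zero.

**Theorem 5.3.** *Let A1 and A2 hold, let $M$ have unit diagonal and spectral condition number $\kappa$, and let $0<\tau\le1/2$. Eliminate in the reverse of the $(\tau/\kappa)$-ordering. Then the process does not break down. It produces a factor $\widetilde L$ with $\lesssim C_h\log^{14}(n\kappa/\tau)$ nonzero entries per column, and*
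$$
|(\widetilde L\widetilde L^T-M)_{ab}|<\tau\qquad\forall a,b\in V .
$$
*Given the ordering, the number of arithmetic operations is $\lesssim C_h^2\,n\log^{28}(n\kappa/\tau)$.*

*Proof.* We use the comparison argument of Meijerink and van der Vorst [16]. Let $S$ be the set of remaining variables and $B$ the current reduced matrix. We claim that $B\ge M^S$ entrywise, and that the off-diagonal entries of $B$ are nonpositive.

Dropping entries preserves both properties. So does elimination, because $B_{ab}-B_{av}B_{vb}/B_{vv}$ is nondecreasing in each of the four entries when $B_{av},B_{vb}\le0<B_{vv}$. This proves the claim, and in particular all pivots are positive.

When $v$ is eliminated, $S=A(v)\cup\{v\}$. Suppose that the entry $(x,v)$, with $x\in A(v)$, is kept. The set $X_{\ell(x)+1}$ is contained in $S$ and contains neither $x$ nor $v$. By item 4 of Lemma 3.1,
$$
\tau\le|B_{xv}|\le|M^S_{xv}|\le G_{X_{\ell(x)+1}}(v,x).
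$$
Since $M$ has unit diagonal, the diagonal entries of $\Theta$ are at most $\kappa$. So $x$ is counted in (5.1) with $\eta=\tau/\kappa$, which bounds the length of the column.

Dropping an entry amounts to changing the same entry of $M$ by less than $\tau$, and each position is dropped at most once. This gives the error bound. Finally, $M$ has $\lesssim dn$ nonzero entries by A2, and each elimination costs the square of the column length. ∎

**Remark 2.** The choice $\tau=\varepsilon/(n\kappa)$ gives $(1-\varepsilon)M\preceq\widetilde L\widetilde L^T\preceq(1+\varepsilon)M$. For planar graphs, exact nested dissection already has $O(n\log n)$ fill [12]. The gain here is that every column is short, so that the operation count is nearly linear instead of $O(n^{3/2})$.

### 5.3 Vertex sparsifiers

To remove the dependence on the number of vertices, we use the following result of Li and Schild [11]. Every network with $k\ge3$ terminals has an $\varepsilon$-sparsifier that is a reweighted minor with $\lesssim k\log k/\varepsilon^2$ edges.

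**Theorem 5.4.** *Consider a $K_h$-minor-free network with $k\ge3$ terminals, whose response matrix has condition number $\kappa$. For every $0<\varepsilon\le1/2$, it has an $\varepsilon$-sparsifier with at most $2k$ vertices and*
$$
\lesssim C_h\,k\log^{14}(k\kappa/\varepsilon)
$$
*edges.*

*Proof.* We make a bounded number of changes, each with relative error $O(\varepsilon)$. The result then follows by dividing $\varepsilon$ by a constant.

*Step 1: size and contrast.* By [11], we may pass to a minor with $m\lesssim k\log k/\varepsilon^2$ edges. Let $\Lambda_1$ be its response matrix and $\lambda_\pm$ its extreme nonzero eigenvalues, so that $\lambda_+/\lambda_-\le3\kappa$.

Lower to $c_+=mk\lambda_+/\varepsilon$ all conductances above this value, obtaining $\Lambda_2\preceq\Lambda_1$. The electrical flow of a zero-sum demand $b$ on $T$ carries at most $\sqrt k\,|b|$ on each edge. By Thomson's principle [13], the pseudoinverses satisfy
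$$
b^T\Lambda_2^\dagger b\le b^T\Lambda_1^\dagger b+\frac{mk|b|^2}{c_+}\le(1+\varepsilon)\,b^T\Lambda_1^\dagger b .
$$

Next, raise to $c_-=\varepsilon\lambda_-/(2m)$ all conductances below this value, obtaining $\Lambda_3\succeq\Lambda_2$. Testing with the previous harmonic extension and using the maximum principle,
$$
g^T\Lambda_3g\le g^T\Lambda_2g+mc_-(\max g-\min g)^2\le g^T\Lambda_2g+\varepsilon\,g^T\Lambda_1g .
$$
After scaling, we may therefore assume that the network has $n\le m+1$ vertices and conductances in $[1,U]$, with $\log(nU)\lesssim\log(k\kappa/\varepsilon)$.

*Step 2: enlarging the terminal set.* Ground a terminal $t_0$. The resulting matrix $M$ satisfies A1 and A2, with $M_{vv}\le nU$ and $\Theta_{vv}\le n$. Build the hierarchy with
$$
X_0=T\setminus\{t_0\},\qquad\eta=\frac\varepsilon{2k^2n^4U^2},
$$
and set $S=\{t_0\}\cup\bigcup_jX_j$. Then $T\subset S$ and $|S|\le2k$. The response matrix $\Lambda_S$ on $S$ is the Laplacian of a network on $S$, whose conductances we denote by $c^S_{sx}$.

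Let $s\ne x$ lie in $S\setminus\{t_0\}$, with $\ell(s)\le\ell(x)$. Neither vertex belongs to $X_{\ell(x)+1}$. By item 4 of Lemma 3.1,
$$
c^S_{sx}\le n^2U^2\,G_{X_{\ell(x)+1}}(s,x).
$$
By (5.1), all but $\lesssim C_h\,k\log^{14}(k\kappa/\varepsilon)$ edges of this network have conductance less than $n^3U^2\eta$. The count of exceptions includes the edges at $t_0$.

*Step 3: truncation.* Delete the edges of conductance less than $n^3U^2\eta$, and let $\widetilde\Lambda_S$ be the remaining Laplacian. At most $2k^2$ edges are deleted. Since all effective resistances are at most $n$, every function $g$ on $S$ satisfies $(g(s)-g(x))^2\le n\,g^T\Lambda_Sg$. Hence
$$
0\le g^T(\Lambda_S-\widetilde\Lambda_S)g\le2k^2n^4U^2\eta\;g^T\Lambda_Sg=\varepsilon\,g^T\Lambda_Sg .
$$
Minimizing over the values on $S\setminus T$ transfers this estimate to the response matrices on $T$. ∎

**Remark 3.** The sparsifier has positive conductances, but it need not be planar or a minor of the original network. If the original network has $n$ vertices and conductances in $[1,U]$, then $\log\kappa\lesssim\log(nU)$. We do not know whether the dependence on $\kappa$ can be removed.

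## 6 Examples

We close with two families that satisfy A1, but for which no ordering gives a polylogarithmic bound in Theorem 5.1.

### 6.1 Complete graphs

Let $M=I-\mathbf 1\mathbf 1^T/(n+1)$, so that $\Theta=I+\mathbf 1\mathbf 1^T$. By (2.1), after any $j-1$ pivots the Green's function on the remaining vertices is $I+\mathbf 1\mathbf 1^T/j$. In every ordering, the last row of $F$ thus contains the entries
$$
\frac1{\sqrt{j(j+1)}},\qquad1\le j<n .
$$
For $n\ge1/\varepsilon$, at least $1/(\sqrt2\,\varepsilon)-2$ of them have relative size at least $\varepsilon$.

A minor-closed class either excludes some $K_h$ or contains all graphs. So a polylogarithmic screening estimate holds on such a class if and only if it is not the class of all graphs.

### 6.2 The three-dimensional grid

Let $M$ be the seven-point Dirichlet Laplacian on $\{1,\dots,m\}^3$. Set $n=m^3$ and $\varepsilon=1/n$, and fix any ordering.

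The standard bound for the Green's function of $\mathbb Z^3$ gives $\Theta_{vx}\lesssim(1+|v-x|)^{-1}$. Moreover $G_{A(x)}(x,x)\ge1/6$. By (2.2) and Lemma 3.1,
$$
0\le F_{vx}\lesssim\frac1{1+|v-x|}.
$$
Let $N_x\le m^3$ be the number of vertices $v$ with $F_{vx}\ge\varepsilon\,\Theta_{vv}^{1/2}$. The sum of column $x$ is then $\lesssim N_x^{2/3}+1$.

On the other hand, the first eigenvector of $M$ shows that $\mathbf 1^T\Theta\mathbf 1\gtrsim m^5$. Therefore
$$
m^5\lesssim\sum_x\Big(\sum_vF_{vx}\Big)^2\lesssim\sum_x\big(N_x^{4/3}+1\big)\le m\sum_xN_x+m^3 .
$$
For large $m$, the average row has $\gtrsim m=n^{1/3}$ entries above the threshold. Bounded degree and constant coefficients thus cannot replace assumption A2.
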